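\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question}{Question}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\spc}{\operatorname{Spc}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\mo}{\mathrm{Mod}^{\omega}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\sz}{\rightsquigarrow}

\title[Thick subcategories and Lubin--Tate points]{Thick subcategories and Lubin--Tate points of commutative ring spectra}
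\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $0<n<\infty$, we classify the thick subcategories of compact $T(n)$-local
modules over an arbitrary $E_\infty$-ring $R$. They correspond to the Thomason
subsets of the stack of maps from $R$ to Lubin--Tate spectra of perfect rings. No
finiteness, regularity or evenness is assumed. We also show that the whole Balmer
spectrum of every $E_\infty$-ring satisfies descent along complex bordism.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalities}
Let $R$ be an $E_\infty$-ring and let $\mo(R)$ be the $\infty$-category of perfect
$R$-modules. A stable subcategory is \emph{thick} if it is closed under retracts.
Balmer \cite{Bal05} attaches to $\mo(R)$ a spectral space $\spc(R)$, whose
\emph{Thomason subsets} (unions of closed sets with quasi-compact complement)
correspond to the thick subcategories. To classify thick subcategories is to
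identify this space with an object of algebraic geometry. For the sphere, the
theorem of Hopkins and Smith \cite{HS} identifies it with the space of the moduli
stack $M_{FG}$ of formal groups. Mathew found the same pattern for $\mathrm{TMF}$
and related rings.

\begin{theorem}[Mathew \cite{Mat15}]\label{mathew}
Let $X$ be a regular, noetherian, separated Deligne--Mumford stack, affine and
flat over $M_{FG}$, and let $R$ be the ring of functions on an even periodic
refinement of $X$. Then $\spc(R)$ is the underlying space of $X$.
\end{theorem}

Other known cases include rings with regular noetherian homotopy \cite{DS} and
rational rings with noetherian homotopy \cite{Mat17}. All of these results begin
with strong hypotheses on $R$, which supply the stack. A general $E_\infty$-ring,
such as an algebraic $K$-theory spectrum or a ring given by generators and
relations, comes with no such presentation. We will show that, in each
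monochromatic layer, a theorem of the same shape holds with no hypotheses.

\subsection{Methods}
Fix a prime $p$ and a height $0<n<\infty$. Let $k=\mathbb F_{p^n}$, with the Honda
formal group. Each perfect $k$-algebra $A$ has a Lubin--Tate spectrum $E(A)$, an
$E_\infty$-ring with
\[ \pi_*E(A)=W(A)[[u_1,\dots,u_{n-1}]][u^{\pm1}],\qquad |u|=2. \]
The stack that we attach to $R$ is the functor
$A\mapsto\mathrm{Map}_{E_\infty}(R,E(A))$. It has points because of the following
theorem.

\begin{theorem}[Burklund--Schlank--Yuan \cite{BSY}]\label{bsy}
Every nonzero $T(n)$-local $E_\infty$-ring maps to $E(L)$ for some algebraically
closed field $L$. The same holds for $E(k)$-algebras.
\end{theorem}

\begin{definition}\label{defspace}
Let $|R|_n$ be the set of $E_\infty$-maps $R\to E(L)$ with $L$ algebraically
closed, where two maps are identified if $E(L)\otimes_RE(L')$ is not
$T(n)$-acyclic. Every map $R\to E(A)$ induces a function $\spec A\to|R|_n$. A
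subset of $|R|_n$ is \emph{closed}, respectively \emph{Thomason}, if its preimage
in every such $\spec A$ is.
\end{definition}

The set $|R|_n$ is introduced in \cite{BSY}, where it is given a compact Hausdorff
\emph{constructible} topology. That topology has no specializations, and so cannot
say which subsets are supports. As in \cite{HS} and \cite{Mat15}, the difficulty
is to show that enough modules exist. In terms of spaces, one must prove that every
specialization in $\spc(R)$ has a geometric cause.

We do this by lifting specializations along maps $R\to B$. The main case is that
in which $B$ is filtered by finite complexes with even cells, the number of cells
growing subexponentially. If a specialization from $P$ to $Q$ does not lift, then
some perfect $B$-module vanishes over $Q$ and generates over $P$. Its truncations
are perfect $R$-modules, whose rank at $Q$ is comparable to the boundary of the
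truncation and whose rank at $P$ is comparable to its volume. This contradicts the
semicontinuity of rank, which we obtain from Schur functors.

\subsection{Results}
Write $\spc_n(R)\subset\spc(R)$ for the fiber over the height $n$ point of the
spectrum of the $p$-local sphere. The \emph{support} of a compact $T(n)$-local
$R$-module $M$ is the set of points of $|R|_n$ at which $E(L)\otimes_RM\neq0$. Our
main result is the following.

\begin{theorem}\label{main}
Let $R$ be any $E_\infty$-ring and let $0<n<\infty$. Support gives a bijection
between the thick subcategories of compact $T(n)$-local $R$-modules and the
Thomason subsets of $|R|_n$. There is a natural homeomorphism
$|R|_n\cong\spc_n(R)$, and this space is a quotient of $\spec A$ for a single map
$R\to E(A)$.
\end{theorem}

It follows from a valuative form of Theorem~\ref{bsy}.

\begin{theorem}\label{valuative}
Let $P,Q\in\spc_n(R)$. Then $Q$ lies in the closure of $P$ if and only if there
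are a perfect valuation ring $V$ over $k$ and an $E_\infty$-map $R\to E(V)$ which
carries the generic point of $\spec V$ to $P$ and the closed point to $Q$.
\end{theorem}

The first step of the proof applies to all heights simultaneously, including $0$
and $\infty$.

\begin{theorem}\label{mudescent}
For every $E_\infty$-ring $R$, the diagram
\[ \spc(MU\otimes MU\otimes R)\rightrightarrows\spc(MU\otimes R)\to\spc(R) \]
is a coequalizer of topological spaces. The thick subcategories of $\mo(R)$
correspond to the Thomason subsets of $\spc(MU\otimes R)$ whose two preimages agree.
\end{theorem}

\begin{corollary}\label{regularcor}
Suppose that $MU_*R$ is even and is a polynomial ring, on countably many
homogeneous generators, over a regular noetherian graded ring. Then $\spc(R)$ is
the underlying space of the stack presented by the graded Hopf algebroid
$(MU_*R,(MU\otimes MU)_*R)$.
\end{corollary}

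This puts the Hopkins--Smith classification and Theorem~\ref{mathew} into one
statement, which also covers $\mathrm{tmf}$, $MSU$, $MSp$ and
$\Sph[t_1,\dots,t_r]$. We also find that thick subcategories never detect the
failure of the telescope conjecture \cite{BHLS}.

\begin{corollary}\label{telescope}
For every $E_\infty$-ring $R$, the map $\spc(L_nR)\to\spc(L_n^fR)$ is a
homeomorphism.
\end{corollary}

For a general $R$, Theorem~\ref{main} does not describe the layers of height $0$
and $\infty$, nor the specializations between layers. For these,
Theorem~\ref{mudescent} only reduces the problem to $MU$-algebras; see
Remark~\ref{transchromatic}.

Several of our ideas come from earlier work. The use of idempotents of symmetric
groups to construct finite complexes is due to J.~Smith (see
\cite[Appendix C]{Rav92}). Kuhn and Lloyd \cite{KL} used it to pass between
supports and inequalities of ranks. Schur functors are applied to rational tensor
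categories by Hyslop \cite{Hys} and to counting cells by Chedalavada and Riedel
\cite{CR}. The comparison of boundary with volume is the F{\o}lner argument
familiar from amenable groups. The transfinite construction in
Section~\ref{sec:general} is modeled on \cite{BSY}; the new point is that it can
be made to preserve a specialization. Descent of Balmer spectra along dualizable
algebras is studied in \cite{BCHNPS}. A descent statement along $\Sph\to MU$ for
central self-maps, from forthcoming work of Burklund, is quoted and used in
\cite{BHLM}.

\section{Ranks of perfect modules}\label{sec:ranks}

In this section we define the rank of a perfect module at a point of $\spc(R)$.
The definition is arranged so that semicontinuity is automatic.

\subsection{Setup}
In Sections~\ref{sec:ranks} and~\ref{sec:lifting}, $R$ is a $p$-local
$E_\infty$-ring and tensor products are over $R$. We use the following standard
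facts \cite{Bal05,Bal10,Nee}.

A perfect module $X$ has a closed support $\supp X\subset\spc(R)$, and we say that
$X$ \emph{is zero at} the points outside it. Tensor products correspond to
intersections of supports. The module $X$ lies in the thick subcategory generated
by $Y$ if and only if $\supp X\subset\supp Y$. We write $P\sz Q$ if $Q$ lies in
the closure of $P$, that is, if every module which is zero at $Q$ is zero at $P$.
The case $P=Q$ is allowed.

The complements of supports are the quasi-compact open sets $U$. Each has a finite
localization $R_U$, an $E_\infty$-ring with spectrum $U$, and we put
$X_U=X\otimes R_U$. A perfect module $X$ is zero at $P$ exactly when $X_U=0$ for
some $U\ni P$. A \emph{constructible neighborhood} of $P$ is a pair $(W,U)$ with
$W$ perfect and $P\in U\cap\supp W$. These intersections form a neighborhood basis
for the constructible topology, which is compact Hausdorff. We may always replace
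$W$ by the algebra $\End(W)$.

The functor $\spc$ carries filtered colimits to limits. A homogeneous element
$x\in\pi_*R$ \emph{vanishes at} $P$ if $P\in\supp R/x$. These elements are the
homogeneous elements of a prime ideal, which defines a spectral map
$\spc(R)\to\spec^h\pi_*R$ to the homogeneous spectrum.

\subsection{Schur functors}
Let $\Pi$ be a finitely generated projective right $\Z_{(p)}[\Sigma_d]$-module; we
call $d$ its \emph{degree}. Idempotents split in the homotopy category of
$R$-modules, so we can form
\[ S_\Pi(X)=\Pi\otimes_{\Z_{(p)}[\Sigma_d]}X^{\otimes d}, \]
a retract of a finite sum of copies of $X^{\otimes d}$. The same formula applies
to filtered modules and to the super vector spaces $\Q^{a|b}$. It commutes with
base change and has the following properties.

\begin{enumerate}
\item[(S1)] There is a decomposition
$S_\Pi(X'\oplus X'')=\bigoplus S_{\Pi'}(X')\otimes S_{\Pi''}(X'')$, over a finite
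list of pairs $(\Pi',\Pi'')$ which depends only on $\Pi$. Indeed $\Q$ and
$\mathbb F_p$ are splitting fields for symmetric groups, so a projective module
for $\Sigma_i\times\Sigma_j$ is a sum of external products of projectives. The
part which is linear in $X'$ is $X'\otimes S_{\Pi|\Sigma_{d-1}}(X'')$.
\item[(S2)] For a cofiber sequence $X'\to X\to X''$, the module $S_\Pi(X)$ has a
finite filtration with associated graded $S_\Pi(X'\oplus X'')$. To see this, apply
$S_\Pi$ to the two-step filtration of $X$.
\item[(S3)] If $X$ is free on $a$ even and $b$ odd generators, then $S_\Pi(X)$ is
free on $\dim S_\Pi(\Q^{a|b})$ generators.
\end{enumerate}

\begin{lemma}\label{staircase}
For each $r\geq1$ there is a projective module $\Pi_r$ such that
$S_{\Pi_r}(\Q^{r|0})\neq0$, while $S_{\Pi_r}(\Q^{c|c})=0$ for all $c<r/2$.
\end{lemma}

\begin{proof}
Consider the partition $\mu=((p-1)r,(p-1)(r-1),\dots,p-1)$. The hook lengths in
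its first column are $pj-1$ for $1\leq j\leq r$, so $\mu$ is a $p$-core. Its
Specht module $\Pi_r$ over $\Z_{(p)}$ therefore has defect zero and is projective.
By \cite[Corollary 1.9]{Del}, the corresponding Schur functor kills $\Q^{a|b}$ if
and only if $\mu_{a+1}>b$. We have $\mu_{r+1}=0$, and $\mu_{c+1}\geq r-c>c$ for
$c<r/2$.
\end{proof}

\begin{definition}
Let $X\in\mo(R)$ and $P\in\spc(R)$. The \emph{rank} $\rho_P(X)$ is the least
$c\geq0$ such that $S_\Pi(X)$ is zero at $P$ for every $\Pi$ with
$S_\Pi(\Q^{c|c})=0$.
\end{definition}

\begin{proposition}\label{rank}
The rank is finite and has the following properties.
\begin{enumerate}
\item It is invariant under suspension, does not increase on passing to retracts,
and is subadditive in cofiber sequences. A module with $c$ cells has rank at most
$c$.
\item If $P\sz Q$, then $\rho_P(X)\leq\rho_Q(X)$.
\item If $W$ is an $R$-algebra which is perfect as a module and nonzero at $P$,
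then $\rho_P(X)\leq\rho_P(X\otimes W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suspension twists $\Pi$ by the sign character, which does not affect the
vanishing of $S_\Pi(\Q^{c|c})$. The assertion about retracts is clear. Let
$X'\to X\to X''$ be a cofiber sequence whose outer terms have ranks $c'$ and
$c''$, and suppose that $S_\Pi$ kills $\Q^{c'|c'}\oplus\Q^{c''|c''}$. For each
pair in (S1), either $S_{\Pi'}(\Q^{c'|c'})=0$ or $S_{\Pi''}(\Q^{c''|c''})=0$.
Hence $S_\Pi(X'\oplus X'')$ is zero at $P$, and so is $S_\Pi(X)$ by (S2). Finally
$\rho_P(R)\leq1$ by (S3). This gives the bound by the number of cells, and
finiteness.

(2) This is immediate from the definition.

(3) The unit gives an equivariant map $X^{\otimes d}\to(X\otimes W)^{\otimes d}$,
which becomes split injective after tensoring with $W$. So $S_\Pi(X)\otimes W$ is
a retract of $S_\Pi(X\otimes W)\otimes W$. If the latter is zero at $P$, then so
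is $S_\Pi(X)$.
\end{proof}

For lower bounds we use the following condition.

\begin{definition}
A perfect module $X$ has \emph{full rank $r$ at $P$} if $S_\Pi(X)$ is nonzero at
$P$ whenever $S_\Pi(\Q^{r|0})\neq0$.
\end{definition}

Lemma~\ref{staircase} shows that such a module satisfies
\begin{equation}\label{lower}
\rho_P(X)\geq r/2.
\end{equation}

\subsection{Algebras with a common point}
Say that an $E_1$-$R$-algebra $C$ \emph{lives at} $P$ if $(C\otimes W)_U\neq0$ for
every constructible neighborhood $(W,U)$ of $P$. We will need the next lemma to
compare points. For rational rings, compare \cite{Hys}. It has no analog in
general rigid tensor categories \cite{BHR}.

\begin{lemma}\label{common}
If $C_1$ and $C_2$ both live at $P$, then $C_1\otimes C_2\neq0$.
\end{lemma}

\begin{proof}
For a perfect module $X$, let $\nu(X)$ be the least degree of a nonzero $\Pi$ for
which $S_\Pi(X)$ is zero at $P$. It is finite by Lemma~\ref{staircase} and
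Proposition~\ref{rank}.

Suppose that a cofiber sequence $X'\to X\to X''$ of perfect modules becomes a
split sequence of $C$-modules after tensoring with an algebra $C$ which lives at
$P$. By induction on $d$, the filtration of $C\otimes X^{\otimes d}$ splits. The
maps in the filtration of $C\otimes S_\Pi(X)$ are then split injective, being
retracts of split injections. Thus $C\otimes S_\Pi(X)\simeq
C\otimes S_\Pi(X'\oplus X'')$. Since $C$ lives at $P$, if $S_\Pi(X)$ is zero at
$P$ then so is $S_\Pi(X'\oplus X'')$. If $X'$ is a shift of $R$, the last sentence
of (S1) now gives $\nu(X)>\nu(X'')$. Likewise $\nu(X)>\nu(X')$ if $X''$ is a shift
of $R$.

Now assume that $C_1\otimes C_2=0$. Since $C_1$ is a filtered colimit of perfect
modules, its unit factors through a map $\eta\colon R\to Z$ with $Z$ perfect and
$C_2\otimes\eta$ null. Let $Z'$ be the cofiber of $\eta$. The sequence
$R\to Z\to Z'$ splits over $C_1$, so $\nu(Z)>\nu(Z')$. The sequence
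$Z\to Z'\to\Sigma R$ splits over $C_2$, so $\nu(Z')>\nu(Z)$. This is absurd.
\end{proof}

\begin{corollary}\label{fiberproduct}
For $E_\infty$-$R$-algebras $B_1,B_2$, the map
\[ \spc(B_1\otimes B_2)\to\spc(B_1)\times_{\spc(R)}\spc(B_2) \]
is surjective.
\end{corollary}

\begin{proof}
Let $P_1,P_2$ lie over $P$, and let $(W_i,U_i)$ be a constructible neighborhood of
$P_i$. The $R$-algebras $\End_{B_i}(W_i)_{U_i}$ live at $P$, so their tensor
product is nonzero. This says that the preimages of the two neighborhoods meet in
$\spc(B_1\otimes B_2)$. By compactness, the preimages of $P_1$ and $P_2$ meet.
\end{proof}

\section{Lifting specializations}\label{sec:lifting}

A specialization $P\sz Q$ \emph{lifts} along a map of spaces if it is the image of
a specialization $P'\sz Q'$. In this section we find classes of $R$-algebras to
which specializations lift. The reason for wanting them is the following lemma.

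\begin{lemma}\label{quotient}
Let $f\colon X'\to X$ be a spectral map of spectral spaces along which every
specialization lifts. A subset of $X$ is closed, respectively Thomason, if and
only if its preimage is.
\end{lemma}

\begin{proof}
A subset is closed, respectively Thomason, exactly when it is stable under
specialization and is closed, respectively open, in the constructible topology.
The first condition can be checked on $X'$ by hypothesis. So can the second,
because a continuous surjection of compact Hausdorff spaces is a quotient map.
\end{proof}

\subsection{A criterion}
Fix a specialization $P\sz Q$ in $\spc(R)$. Our commutative algebras will be
approximated by associative ones, so we need a condition which makes sense for
these.

\begin{definition}
An $E_1$-$R$-algebra $B$ \emph{separates} $P$ from $Q$ if there is a perfect left
$B$-module $Y$ such that:
\begin{enumerate}
\item[(a)] $(Y\otimes W)_U=0$ for some constructible neighborhood $(W,U)$ of $Q$;
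\item[(b)] $(B\otimes W')_{U'}$ lies in the thick subcategory of $B_{U'}$-modules
generated by $Y_{U'}$, for some constructible neighborhood $(W',U')$ of $P$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{criterion}
\leavevmode
\begin{enumerate}
\item If $B$ is an $E_\infty$-$R$-algebra, then $P\sz Q$ lifts to $\spc(B)$ if and
only if $B$ does not separate $P$ from $Q$.
\item If a filtered colimit of $E_1$-$R$-algebras separates $P$ from $Q$, then so
does one of its terms.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a lift $P'\sz Q'$, condition (a) makes $Y$ zero at $Q'$ and condition
(b) makes it nonzero at $P'$, which is impossible. Conversely, suppose that there
is no lift. The fibers $\Phi_P$ and $\Phi_Q$ of $\spc(B)\to\spc(R)$ are compact in
the constructible topology. Hence the closure of $\Phi_P$ consists of the
specializations of its points, and misses $\Phi_Q$. This closure is a filtered
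intersection of supports, so some $\supp Y$ contains $\Phi_P$ and misses $\Phi_Q$.
By compactness again, $\supp Y$ contains the preimage of a constructible
neighborhood of $P$ and misses the preimage of one of $Q$. These are conditions
(b) and (a).

(2) The formation of perfect modules commutes with filtered colimits of
$E_1$-rings. Thus $Y$, the nullhomotopy in (a), and the finitely many cofiber
sequences and retractions in (b) are all defined over one term.
\end{proof}

\subsection{Finite algebras}

\begin{lemma}\label{finite}
An $E_1$-$R$-algebra $B$ which is perfect as an $R$-module and nonzero at $P$ does
not separate $P$ from $Q$.
\end{lemma}

\begin{proof}
A module $Y$ as in the definition would be perfect over $R$. By (a) it is zero at
$Q$, hence at $P$. By (b), $B$ is then zero at $P$.
\end{proof}

\begin{lemma}\label{goingup}
Let $B$ be an $E_\infty$-$R$-algebra. Let $N$ be a perfect $B$-module whose
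underlying $R$-module is perfect and nonzero at $P$. Then $P\sz Q$ lifts to a
specialization in $\supp N\subset\spc(B)$.
\end{lemma}

\begin{proof}
Let $N'$ be a perfect $B$-module which is perfect over $R$. We claim that its
support over $R$ is the image of its support over $B$. If $N'_U=0$, then the
latter misses the preimage of $U$. If the latter misses the fiber over a point,
then by compactness $(N'\otimes W)_U=0$ for a constructible neighborhood of that
point, so $N'$ is zero there. This proves the claim.

Choose $P'\in\supp N$ over $P$. For every perfect $B$-module $Y$ which is nonzero
at $P'$, the module $Y\otimes_BN$ is perfect over $R$. It is nonzero at $P$, hence
at $Q$, and so $\supp Y$ meets the fiber over $Q$. By compactness, the closure of
$P'$ meets this fiber.
\end{proof}

\subsection{Filtered algebras}
We now come to the main technical result.

\begin{theorem}\label{folner}
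Let $B_0\to B_1\to\cdots$ be a filtered $E_1$-$R$-algebra with colimit $B$.
Suppose that there are integers $0=b_{-1}<b_0\leq b_1\leq\cdots$ such that:
\begin{enumerate}
\item the $R$-module $B_j/B_{j-1}$ is built from $b_j-b_{j-1}$ cells, where
$B_j=0$ for $j<0$;
\item $B_j$ has full rank $b_j$ at $P$;
\item $b_j^{1/j}\to1$.
\end{enumerate}
Then $B$ does not separate $P$ from $Q$.
\end{theorem}

\begin{proof}
For each $s\geq1$, condition (3) provides an index $j_s\geq s$ with
$b_{j_s+s}\leq(1+1/s)\,b_{j_s-s}$. Consequently, for every fixed $i\in\Z$,
\begin{equation}\label{boundary}
(b_{j_s+i}-b_{j_s+i-1})/b_{j_s}\longrightarrow0\qquad(s\to\infty).
\end{equation}

Let $U$ be a quasi-compact open set. In the $\infty$-category of $\Z$-filtered
modules over $(B_\bullet)_U$, let $\mathcal F_U$ be the thick subcategory
generated by the reindexed free modules $(B_{\bullet+i})_U$. Let
$\mathcal T_U\subset\mathcal F_U$ be the thick subcategory generated by the
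cofibers of the maps $(B_{\bullet+i-1})_U\to(B_{\bullet+i})_U$. Taking the colimit
of a filtered module is the finite localization which kills these cofibers. By the
Neeman--Thomason theorem \cite{Nee}, it identifies $\mathcal F_U/\mathcal T_U$
with a full subcategory of the perfect $B_U$-modules which contains
$Y\oplus\Sigma Y$ for every perfect $Y$.

Each term $M_j$ of an object $M\in\mathcal F_U$ is a perfect $R_U$-module. For
$x\in U$, call $M$ \emph{small at $x$} if
\[ \rho_x(M_{j_s+i})/b_{j_s}\longrightarrow0\qquad(s\to\infty) \]
for every $i\in\Z$. By Proposition~\ref{rank}(1), the small objects form a thick
subcategory of $\mathcal F_U$. It contains $\mathcal T_U$, by condition (1) and
\eqref{boundary}. We conclude:
\begin{quote}
$(*)$ If $M$ is small at $x$, and the colimit of $M'\in\mathcal F_U$ lies in the
thick subcategory generated by the colimit of $M$, then $M'$ is small at $x$.
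\end{quote}

Suppose now that $Y$ satisfies (a) and (b). We may assume that $W$ and $W'$ are
algebras. After replacing $Y$ by $Y\oplus\Sigma Y$, we may assume that it is the
colimit of some $M\in\mathcal F_{\spc(R)}$. By (a), the colimit of
$(M\otimes W)_U$ is zero, so $M\otimes W$ is small at $Q$ by $(*)$.
Proposition~\ref{rank}(3) shows that $M$ is small at $Q$, and
Proposition~\ref{rank}(2) then shows that $M$ is small at $P$. By (b) and $(*)$,
the filtered module $B_\bullet\otimes W'$ is small at $P$. By
Proposition~\ref{rank}(3), so is $B_\bullet$. But $\rho_P(B_j)\geq b_j/2$ for all
$j$ by \eqref{lower}, which is a contradiction.
\end{proof}

\section{Descent along complex bordism}\label{sec:mu}

In this section we apply Theorem~\ref{folner} to $MU$, and prove
Theorem~\ref{mudescent} and its corollaries. From now on, unadorned tensor
products are over the sphere.

\subsection{The descent theorem}

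\begin{proposition}\label{mulifts}
For every $E_\infty$-ring $R$, every specialization in $\spc(R)$ lifts to
$\spc(MU\otimes R)$.
\end{proposition}

\begin{proof}
A specialization $P\sz Q$ lies in $\spc(R_{(p)})$ for some prime $p$, so we may
assume that $R$ is $p$-local. As an $E_1$-ring, $MU$ is the colimit of the Thom
spectra $X(m)$ of the maps $\Omega SU(m)\to\Omega SU\simeq BU$. By
Lemma~\ref{criterion}, it is enough to show that $X(m)\otimes R$ does not separate
$P$ from $Q$.

The group $\Omega SU(m)$ is equivalent to its subgroup of based loops whose
entries are Laurent polynomials. Let $G_j$ be the subspace of such loops with a
pole of order at most $j$ at the origin. Then $G_i\cdot G_j\subset G_{i+j}$. In
the Bruhat decomposition \cite[Chapter 8]{PS}, $G_j$ is a finite subcomplex with
one even-dimensional cell for each $\lambda\in\Z^m$ such that $\sum\lambda_i=0$
and all $\lambda_i\geq-j$. The number of these cells is
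\[ b_j=\binom{mj+m-1}{m-1}, \]
a polynomial in $j$. The Thom spectra $X(m)_j$ of the $G_j$ thus form a filtered
$E_1$-ring, and $B_j=X(m)_j\otimes R$ satisfies conditions (1) and (3) of
Theorem~\ref{folner}.

If $S_\Pi(\Q^{b_j|0})\neq0$, then $S_\Pi$ applied to the $p$-localization of
$X(m)_j$ is a finite $p$-local spectrum with nonzero rational homology. By
\cite{HS}, it generates the $p$-local sphere as a thick subcategory. So
$S_\Pi(B_j)$ is nonzero at every point of $\spc(R)$, which gives condition (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mudescent}]
By Proposition~\ref{mulifts} and Lemma~\ref{quotient}, the map
$\spc(MU\otimes R)\to\spc(R)$ is a quotient map and detects Thomason subsets. By
Corollary~\ref{fiberproduct}, applied after localizing at a prime, two points have
the same image exactly when they come from one point of
$\spc(MU\otimes MU\otimes R)$.
\end{proof}

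\begin{proof}[Proof of Corollary~\ref{telescope}]
The map $L_n^fR\to L_nR$ becomes an equivalence after tensoring with $MU$
\cite{Rav93}. Now apply Theorem~\ref{mudescent}.
\end{proof}

\subsection{The regular case}
The next lemma is proved in \cite[\S2]{Mat15} and \cite{DS} under noetherian
hypotheses. We need to allow infinitely many variables.

\begin{lemma}\label{regular}
Let $B$ be an even $E_\infty$-ring such that $\pi_*B$ is polynomial, on countably
many homogeneous generators, over a regular noetherian graded ring. Then
$\spc(B)\to\spec^h\pi_*B$ is a homeomorphism.
\end{lemma}

\begin{proof}
Let $\p$ be a homogeneous prime. By adjoining the variables one at a time, we find
a regular sequence $x_1,x_2,\dots$, possibly infinite, which generates the maximal
homogeneous ideal of $\pi_*B_\p$. Each $B_\p/x_i$ admits an $E_1$-$B$-algebra
structure \cite{Ang}. Their tensor product $K(\p)$ over $B$ has a graded field as
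its homotopy ring. The perfect modules killed by $K(\p)$ therefore define a point
over $\p$.

Let $P$ be any point over $\p$, with constructible neighborhood $(W,U)$. The ring
$(K(\p)\otimes_B\End(W))_U$ is a filtered colimit of nonzero rings, so $K(\p)$
lives at $P$. Thus $K(\p)\otimes_BX\neq0$ if $X$ is nonzero at $P$. If instead
$X_U=0$ for some $U\ni P$, then the free $K(\p)$-module $K(\p)\otimes_BX$ is zero,
because $K(\p)_U\neq0$. So $P$ is the point just constructed, and our map is
bijective.

Suppose that $X$ is zero at the point over $\q$. Then the ring
$\End(X)\otimes_BK(\q)$ is zero, so $\End(X)_\q/(x_1,\dots,x_j)=0$ for some finite
$j$. As $\pi_*B_\q$ is coherent, perfect $B_\q$-modules have finitely generated
homotopy, and Nakayama's lemma gives $X_\q=0$. Hence $X$ is zero at the point over
every $\p\subset\q$. So specializations lift, and Lemma~\ref{quotient} applies.
\end{proof}

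\begin{proof}[Proof of Corollary~\ref{regularcor}]
The ring $(MU\otimes MU)_*R$ is polynomial over $MU_*R$. Apply
Lemma~\ref{regular} to the first two terms in Theorem~\ref{mudescent}.
\end{proof}

\begin{remark}
In the situation of Theorem~\ref{mathew}, $MU_*R$ is the ring of functions on the
scheme of coordinates for the formal group over $X$. By \cite[\S5.2]{Mat15}, this
scheme is the limit of a tower of $\mathbb G_a$-torsors over a regular noetherian
affine scheme, so Corollary~\ref{regularcor} applies. The hypothesis for
$\mathrm{tmf}$ is verified in \cite{Mat16}.
\end{remark}

\section{The general case}\label{sec:general}

In this section we prove Theorems~\ref{main} and~\ref{valuative}. Starting with a
specialization in $\spc_n(R)$, we modify $R$ until it becomes a Lubin--Tate
spectrum, and we lift the specialization at every step.

\subsection{Setup}
Fix a finite $p$-local spectrum $F$ of type $n$. The compact $T(n)$-local
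$R$-modules are the perfect $L_n^fR$-modules supported on
$\spc_n(R)=\supp(L_n^fR\otimes F)$. Their thick subcategories therefore correspond
to the Thomason subsets of $\spc_n(R)$. It follows that $\spc_n(R)$ depends only on
$L_{T(n)}R$, and is empty exactly when that ring is zero.

Put $E=E(k)$ and $\m=(p,u_1,\dots,u_{n-1})$. In this section, an
\emph{$E$-algebra} is a $T(n)$-local $E_\infty$-$E$-algebra. The elements of $\m$
vanish at every height $n$ point of an $E$-algebra. Besides Theorem~\ref{bsy}, we
use three facts.

\begin{enumerate}
\item[(E1)] The functor $A\mapsto E(A)$ from perfect $k$-algebras to $E$-algebras
is fully faithful and preserves products. It has a right adjoint
$R\mapsto R^\flat$, the inverse limit of $\pi_0R/\m$ along Frobenius. The algebra
$E(k[t^{1/p^\infty}])$ is the $T(n)$-localization of the monoid algebra
$E\otimes\Sph[t^{1/p^\infty}]$ \cite[\S2]{BSY}.
\item[(E2)] The free $E$-algebra $E\{z\}$ on a class of degree zero is even, and
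its homotopy ring is the $\m$-completion of $E_*[z_1,z_2,\dots]$, with each $z_i$
in the augmentation ideal. Its summand $L_{T(n)}(E\otimes B\Sigma_{j+})$ is a free
$E$-module on even generators. Their number $d_j$ is the number of isomorphism
classes of continuous $\Z_p^n$-sets of order $j$ \cite{Str,Rez}.
\item[(E3)] There is a map $g\colon E\{z\}\to E(A_0)$, where
$A_0=k[t_1^{1/p^\infty},t_2^{1/p^\infty},\dots]$, which sends $z_i$ to $t_i$
modulo $\m$ \cite[\S1.3]{BSY}.
\end{enumerate}

By (E1), an element $a\in R^\flat$ gives a map $\Sph[t^{1/p^\infty}]\to R$. We
denote the image of $t$ by $[a]$. For $P\in\spc_n(R)$, the elements $a$ such that
$[a]$ vanishes at $P$ form a prime ideal of $R^\flat$. An element $x\in\pi_0R$
gives a map $E\{z\}\to R$, and we denote the image of $z_i$ by $z_i(x)$.

\begin{lemma}\label{evencells}
Let $R$ be a $p$-local $E_\infty$-ring and let $X$ be an $R$-module built from $r$
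cells of even dimension. Then $X$ has full rank $r$ at every point of $\spc_n(R)$.
\end{lemma}

\begin{proof}
Suppose that $S_\Pi(X)_U=0$, where $U$ meets $\spc_n(R)$. By Theorem~\ref{bsy}
there is a map $R_U\to E(L)$. Since $E(L)$ is even, $E(L)\otimes_RX$ is free on
$r$ even generators. By (S3), $S_\Pi(\Q^{r|0})=0$.
\end{proof}

\subsection{Modifications of a marked ring}

\begin{definition}
A \emph{marked ring} is an $E_\infty$-ring $R$ together with a specialization
$P\sz Q$ in $\spc_n(R)$. A \emph{map} of marked rings $R\to R'$ is an
$E_\infty$-map which carries the marked points of $R'$ to those of $R$.
\end{definition}

We use the letters $P,Q$ for the marked points of every marked ring. Markings pass
to $T(n)$-localizations and to filtered colimits.

\begin{lemma}\label{stepE}
Every marked ring maps to a marked $E$-algebra.
\end{lemma}

\begin{proof}
By Proposition~\ref{mulifts} we may replace $R$ by $L_n^f(MU\otimes R)$, and so
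assume that $R$ is $L_n$-local. The ring $E$ is the $K(n)$-localization of the
colimit of the rings $E^{hG}$, over the open normal subgroups $G$ of the extended
Morava stabilizer group, and each $E^{hG}$ is $K(n)$-locally dualizable
\cite{DH,Rog}. Hence $E^{hG}\otimes F$ lies in the thick subcategory generated by
$L_nF$ \cite[\S8]{HSt}. Thus $N=R\otimes E^{hG}\otimes F$ is a perfect $R$-module.

If $N_U=0$ for some $U\ni P$, then $R_U\otimes E$ is $T(n)$-acyclic. This is
impossible, since $R_U$ maps to some $E(L)$. So $N$ is nonzero at $P$, and
Lemma~\ref{goingup} lifts the marking to $R\otimes E^{hG}$. By
Lemma~\ref{criterion} it lifts to the colimit, and hence to
$L_{T(n)}(R\otimes E)$.
\end{proof}

\begin{proposition}\label{steps}
Let $R$ be a marked $E$-algebra. In each of the following cases, there is a map
$R\to R'$ of marked $E$-algebras with the stated property.
\begin{enumerate}
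\item Given $r\in\pi_1R$, the image of $r$ is zero.
\item Given $y\in\pi_0R$ such that every $z_i(y)$ vanishes at $P$, the image of
$y$ is zero.
\item Given $x\in\pi_0R$, the image of $x$ comes from $\pi_0E(R'^\flat)$.
\item Given $a\in R^\flat$ such that $[a]$ vanishes at $P$, the image of $a$ in
$R'^\flat$ is zero. Here $R'$ may be taken to be the base change of $R$ along
$E(k[t^{1/p^\infty}])\to E$, $t\mapsto0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) In $T(n)$-local filtered $E_\infty$-$R$-algebras, attach a cell of filtration
one along $r$. Call the result $B_\bullet$. Its associated graded is the free
algebra on a class of degree two and weight one. By (E2) and periodicity,
$B_j/B_{j-1}$ is a free $R$-module on $d_j$ even generators. By
Lemma~\ref{evencells}, $B_j$ has full rank $b_j=d_0+\dots+d_j$ at $P$.
Decomposing sets into orbits gives
\[ \sum_jd_jq^j=\prod_{H}\bigl(1-q^{[\Z_p^n:H]}\bigr)^{-1}, \]
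where $H$ ranges over the open subgroups of $\Z_p^n$. There are at most $l^{n^2}$
subgroups of index $l$, so the product converges for $|q|<1$. Therefore
$b_j^{1/j}\to1$. Theorem~\ref{folner} and Lemma~\ref{criterion} lift the marking
to the colimit $B$ of $B_\bullet$, formed in $R$-modules. Take $R'=L_{T(n)}B$.

(2) Put $B'=R\otimes_{E\{z\}}E$, where $z$ maps to $y$ and to $0$. We will
approximate $B'$ by finite associative algebras. Since $E\{z\}$ is even, $z_i$ is
the image of $t$ under a map of $E_2$-$E$-algebras $E[t]\to E\{z\}$
\cite[\S5.4]{Lur}. Composing with the augmentation gives an $E_2$-map $E[t]\to E$.
So
\[ C_i=E\{z\}\otimes_{E[t]}E \]
is an $E_1$-$E\{z\}$-algebra with underlying module $E\{z\}/z_i$, and it has an
algebra map to $E$. Let $C$ be the tensor product of all the $C_i$ over $E\{z\}$.
Since $E$ is commutative, we obtain a map of algebras $C\to E$. It is an
equivalence modulo $\m$ by (E2), and hence after tensoring with $F$.

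The algebra $B=R\otimes_{E\{z\}}C$ is the colimit of the algebras
$R/(z_1(y),\dots,z_j(y))$, which are perfect and nonzero at $P$. By
Lemmas~\ref{finite} and~\ref{criterion}(2), $B$ does not separate $P$ from $Q$.
Neither does $B'$. Indeed, $B\otimes F\simeq B'\otimes F$. So if $Y$ satisfied (a)
and (b) for $B'$, then the restriction of $Y\otimes F$ to $B$ would be perfect and
would satisfy (a) and (b), with $W'\otimes F$ in place of $W'$. Hence the marking
lifts to $B'$, and we take $R'=L_{T(n)}B'$.

(3) The module $R[t_i]/(t_i-z_i(x))$ over $R[t_i]=R\otimes\Sph[t_i]$ is equivalent
to $R$ as an $R$-module. By Lemma~\ref{goingup}, the marking lifts to $R[t_i]$ in
such a way that $t_i-z_i(x)$ vanishes at $P$. The same lemma lifts it further along
the finite free extensions which adjoin $p$-power roots of $t_i$. Doing this for
all $i$ gives a marking of
\[ R_1=L_{T(n)}(R\otimes_EE(A_0)) \]
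such that every $t_i-z_i(x)$ vanishes at $P$.

Let $w\in\pi_0R_1$ be the image of $g(z)$. By (E3), every $z_i(x)-z_i(w)$ vanishes
at $P$. In the free $E$-algebra on two classes $z',z''$, the element $z_i(z'-z'')$
is killed by the map which identifies $z'$ with $z''$. By (E2), it therefore lies
in the ideal generated by $\m$ and the differences $z_j(z')-z_j(z'')$. So every
$z_i(x-w)$ vanishes at $P$. Apply (2) to $y=x-w$. In the resulting ring $R'$, the
element $x=w$ comes from $E(A_0)$, and the map $E(A_0)\to R'$ factors through
$E(R'^\flat)$ by (E1).

(4) The $E_\infty$-algebra $R\otimes_{\Sph[t^{1/p^\infty}]}\Sph$ is the colimit of
the algebras $R\otimes_{\Sph[t^{1/p^j}]}\Sph$. Their underlying modules are the
cofibers $R/[a^{1/p^j}]$, which are perfect and nonzero at $P$. Now apply
Lemmas~\ref{finite} and~\ref{criterion}.
\end{proof}

\begin{theorem}\label{markedLT}
Every marked ring admits a map of marked rings to $E(A)$, for some perfect
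$k$-algebra $A$.
\end{theorem}

\begin{proof}
Start with the marked $E$-algebra $R_0$ given by Lemma~\ref{stepE}. We construct
marked $E$-algebras $R_\alpha$ for $\alpha\leq\omega_1$, taking $T(n)$-local
colimits at limit ordinals. To pass from $R_\alpha$ to $R_{\alpha+1}$, apply parts
(1), (3) and (4) of Proposition~\ref{steps}, by transfinite composition, to the
images of all the eligible elements of $\pi_1R_\alpha$, $\pi_0R_\alpha$ and
$R_\alpha^\flat$.

Put $R'=R_{\omega_1}$ and $A=R'^\flat$. The $T(n)$-local sphere is
$\omega_1$-compact, so $\pi_*$ commutes with the last colimit. The same is then
true of $(-)^\flat$, which is a countable limit. Therefore $R'$ is even, the
counit $E(A)\to R'$ is surjective on homotopy groups, and $[a]$ does not vanish at
$P$ for any nonzero $a\in A$.

The point $P$ thus survives when we invert all these elements $[a]$. The resulting
ring is not $T(n)$-acyclic, so Theorem~\ref{bsy} gives a map of $E$-algebras
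$R'\to E(L)$ which inverts them. By (E1), the composite $E(A)\to R'\to E(L)$ is
induced by a homomorphism $A\to L$, which must be injective. The composite is then
injective on homotopy groups. It follows that $E(A)\to R'$ is an equivalence.
\end{proof}

\subsection{The case of a Lubin--Tate spectrum}
Choose an $E_1$-algebra structure over $E$ on $K=E/\m$ \cite{Ang}, and put
$K(A)=E(A)\otimes_EK$. Thus $\pi_*K(A)=A[u^{\pm1}]$. If $L$ is a perfect field,
Lemma~\ref{regular} and its proof show that $\spc_n(E(L))$ is a single point, at
which a perfect module is zero exactly when it is killed by $K(L)$.

\begin{proposition}\label{affine}
For every perfect $k$-algebra $A$, the map
\[ \spc_n(E(A))\to\spec A,\qquad P\mapsto\{a:[a]\text{ vanishes at }P\}, \]
is a homeomorphism, natural in $A$.
\end{proposition}

\begin{proof}
The map is natural and spectral. It is surjective, as one sees from the maps
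$E(A)\to E(\kappa(\p))$ to the residue fields. Let $P$ lie over $\p$, and mark
$E(A)$ by $P\sz P$. Apply Proposition~\ref{steps}(4) to all $a\in\p$, and invert
$[a]$ for all $a\notin\p$. Since $E(-)$ preserves colimits, the result is
$E(\kappa(\p))$. So $P$ is the image of the unique point of
$\spc_n(E(\kappa(\p)))$, and our map is bijective.

By Lemma~\ref{quotient}, it remains to lift specializations. Each specialization
in $\spec A$ is the image of the generic and closed points of a perfect valuation
ring $V$. So we may assume that $A=V$, with fraction field $L$ and residue field
$\kappa$. Let $X$ be a perfect $E(V)$-module and put
$H=\pi_*(K(V)\otimes_{E(V)}X)$. Since $V$ is coherent, $H$ is finitely generated
over $V[u^{\pm1}]$. Since $V$ has weak dimension at most one, the K\"unneth
spectral sequence gives an injection
\[ H\otimes_V\kappa\hookrightarrow\pi_*(K(\kappa)\otimes_{E(V)}X). \]
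If $X$ is zero at the closed point, then $H=0$ by Nakayama's lemma. Hence
$K(L)\otimes_{E(V)}X=0$, and $X$ is zero at the generic point.
\end{proof}

In particular, every map $R\to E(A)$ induces a spectral map
$\spec A\to\spc_n(R)$. This is the map meant in Theorem~\ref{valuative}.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{valuative}]
A map $R\to E(V)$ gives a specialization, by continuity. Conversely, by
Theorem~\ref{markedLT} and Proposition~\ref{affine}, a specialization $P\sz Q$ is
the image of a pair of primes $\p\subset\q$ under some map $R\to E(A)$. Choose a
valuation ring $V$ of an algebraic closure of $\kappa(\p)$ which dominates
$(A/\p)_\q$. Then $V$ is perfect, and $R\to E(A)\to E(V)$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Send a map $R\to E(L)$ to the image of the point $\spc_n(E(L))$. If
$E(L)\otimes_RE(L')$ is not $T(n)$-acyclic, then it has a point of height $n$, so
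the two maps give the same point. We obtain a function
\[ \phi\colon|R|_n\to\spc_n(R), \]
compatible with the maps from each $\spec A$ and with supports. It is surjective
by Theorem~\ref{valuative} with $P=Q$.

Suppose that maps to $E(L)$ and $E(L')$ give the same point $P$. Then $K(L)$ and
$K(L')$ both live at $P$, as algebras over $R_{(p)}$. By Lemma~\ref{common},
$K(L)\otimes_RK(L')\neq0$. This is a nonzero $K(L)$-module, so it is not
$T(n)$-acyclic. It is also a module over $E(L)\otimes_RE(L')$, which is therefore
not $T(n)$-acyclic. Thus $\phi$ is bijective.

For each specialization in $\spc_n(R)$, choose a map $R\to E(V_i)$ as in
Theorem~\ref{valuative}, and let $A=\prod_iV_i$. By (E1), these maps assemble into
a map $R\to E(A)$. Every specialization lifts along $\spec A\to\spc_n(R)$. By
Lemma~\ref{quotient}, a subset of $\spc_n(R)$ is closed or Thomason as soon as its
preimage in this one space $\spec A$ is. Conversely, closed and Thomason subsets
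pull back to such subsets along every spectral map. So $\phi$ matches the closed
subsets and the Thomason subsets of Definition~\ref{defspace} with those of
$\spc_n(R)$. The latter classify the thick subcategories of compact $T(n)$-local
$R$-modules, which completes the proof.
\end{proof}

\begin{remark}\label{transchromatic}
Lubin--Tate spectra do not account for all specializations between different
heights. Take $n=1$, $p$ odd, and $R=E[C_p]$. A nontrivial character of $C_p$
defines a rational point of $\spc(R)$. It specializes to a point of height one,
because perfect $R$-modules are $p$-complete. However, $W(A)$ contains no
nontrivial $p$th root of unity, so this rational point is not in the image of
$\spc(E(A))$ for any map $R\to E(A)$.
\end{remark}

\begin{question}
Is there an explicit class of $E_\infty$-rings which realizes, for every $R$, the
specializations between different heights?
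\end{question}

\end{document}
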